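\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\title{Lipschitz isomorphic uniformly convex spaces\\ need not be isomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p\in(1,\infty)\setminus\{2\}$, two nonseparable $L_p$ spaces are shown to be Lipschitz isomorphic although one of them does not embed linearly into the other. This gives a negative answer to the Lipschitz isomorphism problem for superreflexive spaces. It follows that if $\mu$ is a probability measure then $L_p(\mu)$ is determined by its Lipschitz structure if and only if it is separable.
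\end{abstract}

\maketitle

\section{Introduction}

For real Banach spaces $X,Y$ define $d_\Lip(X,Y)\in[1,\infty]$ to be the infimum of $\|f\|_\Lip\|f^{-1}\|_\Lip$ over all bijections $f:X\to Y$, where $\|\cdot\|_\Lip$ denotes the Lipschitz constant. This is the {\bf Lipschitz distance} between $X$ and $Y$. The spaces are said to be Lipschitz isomorphic if $d_\Lip(X,Y)<\infty$, and $X$ is {\bf determined by its Lipschitz structure} if every Banach space that is Lipschitz isomorphic to $X$ is isomorphic to $X$. Here and below, ``isomorphic'' without qualification refers to linear isomorphism.

The Lipschitz isomorphism problem asks when a bi-Lipschitz bijection can be replaced by a linear one. The evidence for a positive answer is strongest when the spaces are superreflexive, i.e., when they admit equivalent uniformly convex norms. By a theorem of Bates, Johnson, Lindenstrauss, Preiss and Schechtman~\cite{BJLPS}, these are exactly the targets for which every Lipschitz function on a finite dimensional ball is almost affine on a sub-ball of definite size. Li and Naor~\cite{LN} gave the first estimate for this size (see~\cite{HN} for an improvement), and used it to reprove, for such targets, Bourgain's quantitative form~\cite{Bou} of Ribe's rigidity theorem~\cite{Rib76}. Linearization extends to separable domains: by Heinrich and Mankiewicz~\cite{HM}, if two separable reflexive spaces are Lipschitz isomorphic then each is isomorphic to a complemented subspace of the other. They deduced that the separable $L_p$ spaces, $p\in(1,\infty)$, are determined by their Lipschitz structure.

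Aharoni and Lindenstrauss~\cite{AL78} found the first pair of Lipschitz isomorphic spaces that are not isomorphic. Their example, like those of~\cite{DGZ,GK}, is nonseparable, and it comes from a quotient operator that has a Lipschitz right inverse but no linear one. By a theorem of Lindenstrauss~\cite{Lin}, reflexive spaces carry no such operators. Separable examples were announced very recently~\cite{OAI1,OAI2,Tan}. The problem for reflexive spaces is a long-standing one (see~\cite[Ch.~7]{BL} for background), and we know of no earlier reflexive counterexample, separable or not. We show here that there are counterexamples among the classical uniformly convex spaces.

For a set $\Gamma$ let $L_p^\Gamma$ denote the $L_p$ space of the product Lebesgue measure on $[0,1]^\Gamma$. For a Banach space $F$ let $\ell_p(\Gamma,F)$ be the $\ell_p$ sum of copies of $F$ indexed by $\Gamma$, and write $\ell_p(\Gamma)=\ell_p(\Gamma,\R)$ and $\ell_p(F)=\ell_p(\N,F)$.

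\begin{theorem}\label{thm:main}
There is a universal constant $C\in(1,\infty)$ such that for every $p\in(1,\infty)$ and every infinite set $\Gamma$ we have
\begin{equation}\label{eq:main}
d_\Lip\left(L_p^\Gamma,\ell_p\left(\Gamma,L_p^\Gamma\right)\right)\le C.
\end{equation}
If $p\neq 2$ and $\Gamma$ is uncountable then $\ell_p(\Gamma,L_p^\Gamma)$ is isomorphic neither to a subspace nor to a quotient of $L_p^\Gamma$.
\end{theorem}

The linear assertion in Theorem~\ref{thm:main} is classical; the new part is~\eqref{eq:main}. It shows that separability cannot be removed from the theorem of Heinrich and Mankiewicz, even if one only asks for a linear embedding and the density character is $\aleph_1$. For probability measures we obtain a complete answer.

\begin{corollary}\label{cor:prob}
Fix $p\in(1,\infty)\setminus\{2\}$ and a probability measure $\mu$. Then $L_p(\mu)$ is determined by its Lipschitz structure if and only if it is separable.
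\end{corollary}

We can also identify all the $L_p$ spaces that are Lipschitz isomorphic to $L_p^\Gamma$.

\begin{theorem}\label{thm:class}
Fix $p\in(1,\infty)\setminus\{2\}$ and an uncountable set $\Gamma$. The following conditions on an arbitrary measure $\mu$ are equivalent.
\begin{enumerate}
\item[(i)] $L_p(\mu)$ is Lipschitz isomorphic to $L_p^\Gamma$.
\item[(ii)] $L_p(\mu)$ is uniformly homeomorphic to $L_p^\Gamma$.
\item[(iii)] $L_p(\mu)$ has density character $|\Gamma|$ and has a subspace isomorphic to $\ell_2(\Gamma)$.
\end{enumerate}
\end{theorem}

In Section~\ref{sec:example} we show that linearization fails even when the bijection is almost isometric and the modulus of uniform convexity has the best possible power type.

\begin{theorem}\label{thm:isometric}
There exist Banach spaces $X,Y$ with $d_\Lip(X,Y)=1$ such that $Y$ is not isomorphic to a subspace of $X$, and the norms of both spaces satisfy
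\begin{equation}\label{eq:2 convex}
2\|x\|^2+\|y\|^2\le\|x+y\|^2+\|x-y\|^2.
\end{equation}
\end{theorem}

All of our examples are nonseparable. By~\cite{HM}, this is forced by the fact that one space of each pair does not embed linearly into the other. A separable reflexive counterexample would have to consist of two nonisomorphic spaces that are complemented in each other, and our method does not decide whether one exists.

\begin{question}
Are Lipschitz isomorphic separable superreflexive spaces isomorphic?
\end{question}

\subsection{An absorption theorem}\label{sec:absorption}

The bijections above all come from one construction. Fix $p\in[1,\infty)$, $K\in[1,\infty)$, a set $\Gamma$, and Banach spaces $E,F$. For $N\in\N$, a {\em system of order $N$} in $E$ is a family of bounded linear operators $\{J_\gamma:F\to E\}_{\gamma\in\Gamma}$ and $\{P_\gamma:E\to F\}_{\gamma\in\Gamma}$ such that $P_\gamma J_\gamma$ is the identity, $P_\gamma J_{\gamma'}=0$ if $\gamma\neq\gamma'$, and every $S\subseteq\Gamma$ with $|S|\le N$ satisfies
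\begin{equation}\label{eq:system}
\forall\, f\in E,\quad \frac{\|f\|}{K}\le\bigg(\sum_{\gamma\in S}\|P_\gamma f\|^p+\Big\|f-\sum_{\gamma\in S}J_\gamma P_\gamma f\Big\|^p\bigg)^{1/p}\le K\|f\|.
\end{equation}
We call $\ell_p(\Gamma,F)$ a {\bf sparse summand} of $E$ with constant $K$ if $E$ has such a system for every $N\in\N$. The system may depend on $N$, and nothing is required of sets with more than $N$ elements.

Throughout, we set $\lambda=1$ if $p=2$ and $F$ is a Hilbert space, and $\lambda=\sqrt2$ otherwise.

\begin{theorem}\label{thm:absorb}
Suppose that $\ell_p(\Gamma,F)$ is a sparse summand with constant $K$ of each of the Banach spaces $\{E_k\}_{k=1}^\infty$, and let $X=\left(\bigoplus_{k=1}^\infty E_k\right)_p$. Then
$$
d_\Lip\left(\ell_p(\Gamma,F)\oplus_pX,X\right)\le\lambda^2K^4.
$$
\end{theorem}

To explain the proof, choose in $E_k$ a system of order $N_k$, where $N_k\to\infty$. An element of $X$ then has a sequence of coefficients for each $\gamma\in\Gamma$. We wish to store in it an additional vector $z\in\ell_p(\Gamma,F)$ by inserting $z_\gamma$ somewhere in the $\gamma$th sequence and shifting the subsequent terms. This can be controlled by~\eqref{eq:system} if at most $N_k$ of the sequences are changed in position $k$. When $\Gamma$ is uncountable, the positions of insertion therefore cannot be fixed in advance. We let them depend on the input instead: the insertion is postponed for as long as $z_\gamma$ and the coefficients that it passes are small. Since a vector in the unit ball has boundedly many large coefficients, boundedly many sequences are changed in each position.

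Three earlier ideas enter this argument. Absorbing a space into a sum of better and better approximations of it is the method of Ribe~\cite{Rib84} and Aharoni and Lindenstrauss~\cite{AL85} for constructing uniform homeomorphisms. The mapping of Section~\ref{sec:shift}, which treats a single index $\gamma$, is a variant of the Lipschitz isomorphisms of $\ell_2$ of Ives and Preiss~\cite{IP}, whose derivative at some points is not surjective. Finally, applying one nonlinear mapping to every coordinate, and exploiting the small coordinates of a vector, is how the obstructions to affine approximation in~\cite[Thm.~2.7]{BJLPS} and~\cite[Sec.~4]{LN} are built.

\section{A nonlinear shift}\label{sec:shift}

Fix $p\in[1,\infty)$, a Banach space $F$ and $\eta\in(0,1)$. Set
$$
M\eqdef e^{5/\eta}\qquad\mathrm{and}\qquad r_k\eqdef(3M)^{-k}.
$$
For $m\in\N$ let $\pi_m$ be the projection of $\ell_p(F)$ onto its first $m$ coordinates, and define
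\begin{align*}
D_m&\eqdef\left\{(z,x)\in F\oplus_p\ell_p(F):\ \|z\|\le r_m\ \mathrm{and}\ \|x_j\|\le r_j\ \mathrm{for\ all}\ j\le m\right\},\\
D_m'&\eqdef\left\{y\in\ell_p(F):\ \|y_{m+1}\|\le r_m\ \mathrm{and}\ \|y_j\|\le r_j\ \mathrm{for\ all}\ j\le m\right\}.
\end{align*}
These are two decreasing sequences of closed convex sets that contain the origin. Let $D_\infty,D_\infty'$ be their intersections and let $D_0,D_0'$ be the whole spaces. Accordingly, $\pi_0=0$ and $\pi_\infty$ is the identity.

\begin{lemma}\label{lem:shift}
There is a bijection $h:F\oplus_p\ell_p(F)\to\ell_p(F)$ with $h(0)=0$ that has the following properties.
\begin{enumerate}
\item[(a)] Both $h$ and $h^{-1}$ are $(\lambda+\eta)$-Lipschitz.
\item[(b)] $\|h(\sigma u)-\sigma h(u)\|\le\eta(1-\sigma)\|u\|$ for every $u\in F\oplus_p\ell_p(F)$ and $\sigma\in[0,1]$.
\item[(c)] For every $m\in\N\cup\{0,\infty\}$ we have $h(D_m)=D_m'$, and every $(z,x)\in D_m$ satisfies
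\begin{equation}\label{eq:locality}
\pi_mh(z,x)=\pi_mx\qquad\mathrm{and}\qquad h(z,x-\pi_mx)=h(z,x)-\pi_mx.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $(z,x)$ with the sequence $(z,x_1,x_2,\ldots)\in\ell_p(F)$. We will move $z$ to the right by successive rotations of adjacent coordinates.

For $k\in\N$ and $\theta\in\R$ let $R_k(\theta)$ be the linear operator on $\ell_p(F)$ that replaces $(u_k,u_{k+1})$ by
$$
\left(u_k\cos\theta+u_{k+1}\sin\theta,\,-u_k\sin\theta+u_{k+1}\cos\theta\right)
$$
and fixes the other coordinates. Since $|\cos\theta|+|\sin\theta|\le\sqrt2$, and rotations are isometries in the Hilbertian case, we have $\|R_k(\theta)\|\le\lambda$. The operator $R_k(\pi/2)$ is always an isometry. The formula $\nu(a,b)=\max_{\theta}\|a\cos\theta+b\sin\theta\|$ defines a rotation invariant norm on $F\times F$, and
\begin{equation}\label{eq:nu}
\max\{\|a\|,\|b\|\}\le\nu(a,b)\le\sqrt2\max\{\|a\|,\|b\|\}.
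\end{equation}
For $u\in\ell_p(F)$ define
$$
\rho_k(u)\eqdef\max\big\{\nu(u_k,u_{k+1}),\,\|u_1\|-r_1,\ldots,\|u_{k-1}\|-r_{k-1}\big\}.
$$
The function $\rho_k$ is $\sqrt2$-Lipschitz and invariant under the operators $R_k(\theta)$. Let $\chi:[0,\infty)\to[0,1]$ equal $1$ on $[0,1]$, vanish on $[M,\infty)$, and satisfy $\chi(s)=1-(\log s)/\log M$ for $s\in[1,M]$. Set
$$
\theta_k(u)\eqdef\frac{\pi}{2}\chi\left(\frac{\rho_k(u)}{3r_k}\right)\qquad\mathrm{and}\qquad\Sigma_k(u)\eqdef R_k(\theta_k(u))u.
$$
By the invariance of $\rho_k$, the mapping $\Sigma_k$ is a bijection, with $\Sigma_k^{-1}(u)=R_k(-\theta_k(u))u$. It coincides with $R_k(\pi/2)$ where $\rho_k\le3r_k$, and with the identity where $\rho_k\ge3Mr_k=r_{k-1}$.

The derivative of $\theta\mapsto R_k(\theta)u$ has norm at most $2\nu(u_k,u_{k+1})\le2\rho_k(u)$. Hence, if $\rho_k(u)\le\rho_k(u')$ then
\begin{equation}\label{eq:angle}
\left\|R_k(\theta_k(u))u-R_k(\theta_k(u'))u\right\|\le\frac{\pi\rho_k(u)}{\log M}\log\frac{\rho_k(u')}{\rho_k(u)}\le\frac{\pi\left(\rho_k(u')-\rho_k(u)\right)}{\log M}\le\eta\|u-u'\|,
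\end{equation}
where the first two quantities are $0$ if $\rho_k(u)=0$. Together with $\|R_k(\theta_k(u'))(u-u')\|\le\lambda\|u-u'\|$, this shows that $\Sigma_k$ is $(\lambda+\eta)$-Lipschitz. The same argument applies to $\Sigma_k^{-1}$.

Let $h_n=\Sigma_n\circ\cdots\circ\Sigma_1$, with $h_0$ the identity. The Lipschitz constants do not accumulate in this composition because of the implication
\begin{equation}\label{eq:stop}
\rho_k(u)\ge3r_k\implies\forall\, j>k,\quad\rho_j(u)>r_{j-1}.
\end{equation}
To verify~\eqref{eq:stop}, note that if $\rho_k(u)\ge3r_k$ then by~\eqref{eq:nu} either $\|u_k\|>2r_k$, or $\|u_{k+1}\|>2r_k$, or $\|u_i\|-r_i\ge3r_k$ for some $i<k$. In each case $\rho_{k+1}(u)>r_k$. Since $r_k\ge3r_{k+1}$, we conclude by induction.

Fix $n\in\N$ and $u\in\ell_p(F)$. Let $k$ be the least index in $\{1,\ldots,n\}$ with $\rho_k(h_{k-1}(u))\ge3r_k$, and set $k=n$ if there is no such index. For $j<k$ the mapping $\Sigma_j$ coincides with $R_j(\pi/2)$ near $h_{j-1}(u)$. If $k<j\le n$ then $\rho_k(h_k(u))=\rho_k(h_{k-1}(u))\ge3r_k$, so by~\eqref{eq:stop} the mapping $\Sigma_j$ is the identity near $h_k(u)$. Thus there is a surjective linear isometry $V$ such that
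\begin{equation}\label{eq:local form}
h_n=\Sigma_k\circ V\quad\mathrm{on\ a\ neighborhood\ of}\ u.
\end{equation}
It follows that the homeomorphisms $h_n$ and $h_n^{-1}$ are $(\lambda+\eta)$-Lipschitz near every point, and therefore globally.

Next, fix $u\in\ell_p(F)$ and $\sigma\in(0,1]$, and define $\phi(t)=h_n(tu)/t$ for $t\in[\sigma,1]$. By~\eqref{eq:local form}, near any given point of $[\sigma,1]$ we can write $\phi(t)=R_k(\theta_k(tVu))Vu$. An application of~\eqref{eq:angle} to the vectors $sVu$ and $tVu$, in the appropriate order, shows that $\sigma\|\phi(s)-\phi(t)\|\le\eta|s-t|\cdot\|u\|$ for $s,t$ near that point. Consequently,
\begin{equation}\label{eq:homogeneous n}
\|h_n(\sigma u)-\sigma h_n(u)\|=\sigma\|\phi(\sigma)-\phi(1)\|\le\eta(1-\sigma)\|u\|.
\end{equation}

Since $\|\Sigma_k(u)-u\|\le2\rho_k(u)\theta_k(u)\le\pi r_{k-1}$ for all $u$, the sequence $\{h_n\}_{n=1}^\infty$ converges uniformly to a mapping $h$ with $h(0)=0$. It obeys the same bi-Lipschitz bounds as $h_n$, so its range is closed. Its range is also dense, because $h(h_n^{-1}(y))\to y$ for every $y$. This proves (a), and it shows that $h_n^{-1}\to h^{-1}$ pointwise. Assertion (b) follows from~\eqref{eq:homogeneous n}.

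It remains to prove (c), which is trivial when $m=0$. Fix $m\in\N$ and $(z,x)\in D_m$. For every $k\le m$ we have
$$
\rho_k\left(x_1,\ldots,x_{k-1},\pm z,x_k,x_{k+1},\ldots\right)\le\sqrt2r_k<3r_k.
$$
Hence
$$
h_m(z,x)=\left(x_1,\ldots,x_m,(-1)^mz,x_{m+1},x_{m+2},\ldots\right),
$$
so (c) holds with $h$ replaced by $h_m$.

Now take $k>m$. Then $\Sigma_k$ fixes the first $m$ coordinates, and $\Sigma_k(D_m')=D_m'$. The latter assertion is clear if $k>m+1$. If $k=m+1$ it holds because $\Sigma_{m+1}$ is the identity outside the invariant set $\{\rho_{m+1}<r_m\}$, on which $\|u_{m+1}\|<r_m$. Moreover, every $u\in D_m'$ satisfies $\rho_k(u-\pi_mu)=\rho_k(u)$, and therefore $\Sigma_k(u-\pi_mu)=\Sigma_k(u)-\pi_mu$. By induction, (c) holds for this $m$ with $h$ replaced by $h_n$ for every $n\ge m$. Since $D_m$ and $D_m'$ are closed, we may let $n\to\infty$.

Finally, taking intersections gives $h(D_\infty)=D_\infty'$. If $(z,x)\in D_\infty$ then $z=0$, and $h(z,x)=x$ by the case of finite $m$. This is~\eqref{eq:locality} for $m=\infty$.
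\end{proof}

\section{Proof of Theorem~\ref{thm:absorb}}\label{sec:proof}

We keep the notation of Section~\ref{sec:shift}. Write $L=K^2(\lambda+\eta)$, and assume that $\eta$ is so small that $K^2\eta<1/L$. For each $k\in\N$ fix an integer
\begin{equation}\label{eq:Nk}
N_k\ge2(k+1)\left(\frac{KL}{r_k}\right)^p
\end{equation}
and a system $\{J_{k,\gamma},P_{k,\gamma}\}_{\gamma\in\Gamma}$ of order $N_k$ in $E_k$. For $f=(f_k)_{k=1}^\infty\in X$ and $\gamma\in\Gamma$ write
$$
P_\gamma f\eqdef\left(P_{k,\gamma}f_k\right)_{k=1}^\infty\in\ell_p(F).
$$
Set $Z=\ell_p(\Gamma,F)$ and $W=\ell_p(\Gamma,\ell_p(F))$. Define $\mathbf h:Z\oplus_pW\to W$ by $\mathbf h(z,w)=(h(z_\gamma,w_\gamma))_{\gamma\in\Gamma}$. Since $h(0)=0$, summing $p$th powers shows that $\mathbf h$ is a bijection with properties (a) and (b) of Lemma~\ref{lem:shift}.

The family $(P_\gamma f)_{\gamma\in\Gamma}$ need not belong to $W$, so we will have to truncate it. Call a sequence $\cS=(S_k)_{k=1}^\infty$ of subsets of $\Gamma$ {\em admissible} if $S_1\subseteq S_2\subseteq\cdots$ and $|S_k|\le N_k$ for all $k$. Given such a sequence, let $m(\gamma)\in\N\cup\{0,\infty\}$ be the number of indices $k$ for which $\gamma\notin S_k$. Thus $\gamma\in S_k$ if and only if $k>m(\gamma)$. Let $W_\cS$ consist of those $w\in W$ with $\pi_{m(\gamma)}w_\gamma=0$ for all $\gamma\in\Gamma$. Define $P:X\to W_\cS$, $J:W_\cS\to X$ and $Q:X\to X$, all of which depend on $\cS$, by
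$$
(Pf)_\gamma\eqdef P_\gamma f-\pi_{m(\gamma)}P_\gamma f,\qquad(Jw)_k\eqdef\sum_{\gamma\in S_k}J_{k,\gamma}w_{\gamma,k},\qquad Qf\eqdef f-JPf.
$$
By~\eqref{eq:system} we have $\|P\|,\|J\|\le K$ and
\begin{equation}\label{eq:splitting}
\forall\, f\in X,\quad\frac{\|f\|}{K}\le\left(\|Pf\|^p+\|Qf\|^p\right)^{1/p}\le K\|f\|.
\end{equation}
Also, $P_\gamma Jw=w_\gamma$ for every $\gamma\in\Gamma$ and $w\in W_\cS$. Therefore $PJ$ is the identity, $PQ=0$ and $QJ=0$. Finally, define
\begin{align*}
A_\cS&\eqdef\left\{(z,f)\in Z\oplus_pX:\ (z_\gamma,P_\gamma f)\in D_{m(\gamma)}\ \mathrm{for\ all}\ \gamma\in\Gamma\right\},\\
A_\cS'&\eqdef\left\{g\in X:\ P_\gamma g\in D_{m(\gamma)}'\ \mathrm{for\ all}\ \gamma\in\Gamma\right\}.
\end{align*}
Both sets are convex and contain the origin.

\begin{lemma}\label{lem:cover}
Any two points of the unit ball of $Z\oplus_pX$ belong to $A_\cS$ for a common admissible $\cS$. Every $g\in X$ with $\|g\|\le L$ belongs to $A_\cS'$ for some admissible $\cS$.
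\end{lemma}

\begin{proof}
If $f\in X$ satisfies $\|f\|\le L$ then for every $j\in\N$ and $r\ge r_j$ we have
\begin{equation}\label{eq:count}
\left|\left\{\gamma\in\Gamma:\ \|P_{j,\gamma}f_j\|>r\right\}\right|\le\left(\frac{KL}{r}\right)^p.
\end{equation}
Indeed, if this set has $n\le N_j$ distinct elements then $nr^p\le(KL)^p$ by~\eqref{eq:system}, and by~\eqref{eq:Nk} this excludes $n=N_j$.

Suppose that $\|(z,f)\|\le1$. At most $r_k^{-p}$ indices satisfy $\|z_\gamma\|>r_k$. Since $D_k$ is defined by $k+1$ inequalities, it follows from~\eqref{eq:count} that the set $\{\gamma:\ (z_\gamma,P_\gamma f)\notin D_k\}$ has at most $(k+1)(KL/r_k)^p\le N_k/2$ elements. These sets increase with $k$. Given two points of the unit ball, take $S_k$ to be the union of the two corresponding sets. For the second assertion take $S_k=\{\gamma:\ P_\gamma g\notin D_k'\}$ and count in the same way.
\end{proof}

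For a point $(z,f)$ that belongs to $A_\cS$ for some admissible $\cS$, define
\begin{equation}\label{eq:def Phi}
d_\gamma\eqdef h(z_\gamma,P_\gamma f)-P_\gamma f\qquad\mathrm{and}\qquad\Phi(z,f)\eqdef f+\bigg(\sum_{\gamma\in\Gamma}J_{k,\gamma}d_{\gamma,k}\bigg)_{k=1}^\infty.
\end{equation}
Observe that~\eqref{eq:def Phi} makes no reference to $\cS$.

\begin{lemma}\label{lem:Phi}
For every admissible $\cS$, formula~\eqref{eq:def Phi} defines a bijection $\Phi:A_\cS\to A_\cS'$ with $\Phi(0)=0$. For all $v,v'\in A_\cS$ and $\sigma\in[0,1]$ we have
\begin{equation}\label{eq:Phi bilip}
\frac1L\|v-v'\|\le\|\Phi(v)-\Phi(v')\|\le L\|v-v'\|,
\end{equation}
and
\begin{equation}\label{eq:Phi homogeneous}
\|\Phi(\sigma v)-\sigma\Phi(v)\|\le K^2\eta(1-\sigma)\|v\|.
\end{equation}
\end{lemma}

\begin{proof}
Fix $(z,f)\in A_\cS$. By~\eqref{eq:locality}, applied with $m=m(\gamma)$,
$$
\pi_{m(\gamma)}d_\gamma=0\qquad\mathrm{and}\qquad d_\gamma=h\left(z_\gamma,(Pf)_\gamma\right)-(Pf)_\gamma.
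$$
Thus $d=\mathbf h(z,Pf)-Pf$ belongs to $W_\cS$. In particular, each sum in~\eqref{eq:def Phi} has finitely many nonzero terms, and
\begin{equation}\label{eq:Phi local}
\Phi(z,f)=f+Jd=Qf+J\mathbf h(z,Pf)\in X.
\end{equation}
It follows that $P\Phi(z,f)=\mathbf h(z,Pf)$ and $Q\Phi(z,f)=Qf$. In other words, if $X$ is identified with $W_\cS\oplus_pQ(X)$ via $f\mapsto(Pf,Qf)$, then $\Phi$ acts as $\mathbf h$ on $Z\oplus_pW_\cS$ and as the identity on $Q(X)$. Hence~\eqref{eq:Phi bilip} follows from~\eqref{eq:splitting} and property (a) of $\mathbf h$. Similarly, \eqref{eq:Phi homogeneous} follows from~\eqref{eq:Phi local}, property (b) of $\mathbf h$, and the bounds $\|P\|,\|J\|\le K$.

For every $\gamma\in\Gamma$ we have $P_\gamma\Phi(z,f)=P_\gamma f+d_\gamma=h(z_\gamma,P_\gamma f)\in D'_{m(\gamma)}$, so $\Phi(A_\cS)\subseteq A_\cS'$. Conversely, given $g\in A_\cS'$ define
$$
(z_\gamma,x_\gamma)\eqdef h^{-1}(P_\gamma g)\in D_{m(\gamma)}\qquad\mathrm{and}\qquad w_\gamma\eqdef x_\gamma-\pi_{m(\gamma)}x_\gamma.
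$$
By~\eqref{eq:locality} we have $\pi_{m(\gamma)}x_\gamma=\pi_{m(\gamma)}P_\gamma g$ and $h(z_\gamma,w_\gamma)=(Pg)_\gamma$. Hence $(z,w)=\mathbf h^{-1}(Pg)$, which shows that $z\in Z$ and $w\in W_\cS$. Set $f=Qg+Jw$. Then
$$
P_\gamma f=P_\gamma g-(Pg)_\gamma+w_\gamma=\pi_{m(\gamma)}x_\gamma+w_\gamma=x_\gamma,
$$
so $(z,f)\in A_\cS$. Since $Pf=w$ and $Qf=Qg$, identity~\eqref{eq:Phi local} gives $\Phi(z,f)=Qg+JPg=g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorb}]
By Lemma~\ref{lem:cover} and Lemma~\ref{lem:Phi}, the mapping $\Phi$ is defined on the whole unit ball of $Z\oplus_pX$, where it satisfies~\eqref{eq:Phi bilip} and~\eqref{eq:Phi homogeneous}. Let $H:Z\oplus_pX\to X$ be the positively homogeneous extension of its restriction to the unit sphere, i.e., $H(0)=0$ and $H(v)=\|v\|\Phi(v/\|v\|)$ for $v\neq0$.

Suppose that $\|v'\|\le\|v\|=1$. Then $H(v)=\Phi(v)$, and by~\eqref{eq:Phi homogeneous},
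$$
\|H(v')-\Phi(v')\|\le K^2\eta\left(1-\|v'\|\right)\le K^2\eta\|v-v'\|.
$$
In combination with~\eqref{eq:Phi bilip}, this gives
\begin{equation}\label{eq:H}
\left(\frac1L-K^2\eta\right)\|v-v'\|\le\|H(v)-H(v')\|\le\left(L+K^2\eta\right)\|v-v'\|.
\end{equation}
By homogeneity, \eqref{eq:H} holds for all $v,v'\in Z\oplus_pX$.

To see that $H$ is surjective, take $g\in X$ with $\|g\|=L$. By Lemma~\ref{lem:cover} there is an admissible $\cS$ such that $A_\cS'$ contains $g$, and hence the segment $[0,g]$. By Lemma~\ref{lem:Phi}, the preimage of this segment in $A_\cS$ is a path from the origin to a vector of norm at least $1$. This path contains a unit vector $v$, and $H(v)=\Phi(v)=\sigma g$ for some $\sigma\in(0,1]$. The range of $H$ therefore contains the whole ray through $g$.

We have shown that $d_\Lip(Z\oplus_pX,X)\le(L+K^2\eta)/(1/L-K^2\eta)$, which tends to $\lambda^2K^4$ as $\eta\to0$.
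\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Theorem~\ref{thm:class}}\label{sec:Lp}

The systems that we need in $L_p$ come from independent symmetric three-valued random variables, as in the work of Rosenthal~\cite{Ros}.

\begin{lemma}\label{lem:three valued}
Fix $p\in(1,\infty)$, a set $\Gamma$ and a Banach space $F$. Then $\ell_p(\Gamma,F)$ is a sparse summand with constant $7$ of the Lebesgue--Bochner space $L_p([0,1]^\Gamma,F)$.
\end{lemma}

\begin{proof}
Fix $N\in\N$, and set $q=p/(p-1)$ and $\delta=N^{-\max\{p,q\}}$. For $\omega\in[0,1]^\Gamma$ let $\xi_\gamma(\omega)$ equal $1$ if $\omega_\gamma\in[0,\delta/2)$, equal $-1$ if $\omega_\gamma\in[\delta/2,\delta)$, and equal $0$ otherwise. Define
$$
J_\gamma a\eqdef\delta^{-1/p}\xi_\gamma a\qquad\mathrm{and}\qquad P_\gamma f\eqdef\delta^{-1/q}\int\xi_\gamma f\,d\omega.
$$
Then $P_\gamma J_\gamma$ is the identity, and $P_\gamma J_{\gamma'}=0$ for $\gamma\neq\gamma'$ by independence.

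Fix $S\subseteq\Gamma$ with $|S|\le N$ and write $n=\sum_{\gamma\in S}|\xi_\gamma|$. For each $\gamma\in S$, the event $\{\xi_\gamma\neq0\ \mathrm{and}\ n\ge2\}$ has probability at most $N\delta^2$. So, by H\"older's inequality, for $s\in\{p,q\}$ and $b\in[0,\infty)^S$ we have
\begin{equation}\label{eq:almost disjoint}
\int\bigg(\sum_{\gamma\in S}b_\gamma|\xi_\gamma|\bigg)^sd\omega\le\sum_{\gamma\in S}b_\gamma^s\int|\xi_\gamma|n^{s-1}d\omega\le\left(\delta+N^s\delta^2\right)\sum_{\gamma\in S}b_\gamma^s\le2\delta\sum_{\gamma\in S}b_\gamma^s.
\end{equation}
The case $s=p$ of~\eqref{eq:almost disjoint} gives $\|\sum_{\gamma\in S}J_\gamma a_\gamma\|\le2(\sum_{\gamma\in S}\|a_\gamma\|^p)^{1/p}$. The case $s=q$ gives
$$
\sum_{\gamma\in S}b_\gamma\|P_\gamma f\|\le\delta^{-1/q}\int\|f(\omega)\|\sum_{\gamma\in S}b_\gamma|\xi_\gamma(\omega)|\,d\omega\le2\|f\|\cdot\|b\|_q,
$$
and therefore $(\sum_{\gamma\in S}\|P_\gamma f\|^p)^{1/p}\le2\|f\|$. By the triangle inequality, the middle term of~\eqref{eq:system} lies between $\|f\|/3$ and $7\|f\|$.
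\end{proof}

The next lemma is classical (see Enflo and Rosenthal~\cite{ER}); we include its short proof for completeness.

\begin{lemma}\label{lem:no lp}
If $p\in(1,\infty)\setminus\{2\}$, $\Gamma$ is uncountable and $\mu$ is a probability measure, then $\ell_p(\Gamma)$ is not isomorphic to a subspace of $L_p(\mu)$.
\end{lemma}

\begin{proof}
Assume for contradiction that $\{f_\gamma\}_{\gamma\in\Gamma}\subseteq L_p(\mu)$ and $B\in[1,\infty)$ satisfy $\|a\|_p\le\|\sum_\gamma a_\gamma f_\gamma\|_p\le B\|a\|_p$ for all $a\in\ell_p(\Gamma)$.

Suppose that $p>2$. Since $\Gamma$ is uncountable, there is $c>0$ such that $\|f_\gamma\|_2\ge c$ for infinitely many $\gamma$. Some signed sum of $n$ of these functions has $L_2$ norm at least $c\sqrt n$. Thus $c\sqrt n\le Bn^{1/p}$ for all $n$, which is false.

Suppose that $p<2$. Each $f_\gamma$ is within distance $\frac12$ in $L_p(\mu)$ of some $g_\gamma\in L_2(\mu)$, and there is $c<\infty$ such that $\|g_\gamma\|_2\le c$ for infinitely many $\gamma$. Average the norms of the signed sums of $n$ of the corresponding functions $f_\gamma=g_\gamma+(f_\gamma-g_\gamma)$. Since $L_p(\mu)$ has type $p$ with constant $1$, we get $n^{1/p}\le c\sqrt n+n^{1/p}/2$ for all $n$, which is false as well.
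\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $F=L_p^\Gamma$. Since $\Gamma$ is infinite, $L_p([0,1]^\Gamma,F)$ is isometric to $F$. So is $\ell_p(F)$, as one sees by partitioning one of the factors $[0,1]$ into infinitely many intervals. Also, $\ell_p(\Gamma,F)\oplus_pF$ is isometric to $\ell_p(\Gamma,F)$. Lemma~\ref{lem:three valued} and Theorem~\ref{thm:absorb} now yield~\eqref{eq:main} with $C=2\cdot7^4$. The assertion about subspaces follows from Lemma~\ref{lem:no lp}. The assertion about quotients follows by duality from the same lemma with $p$ replaced by $p/(p-1)$.
\end{proof}

We will use Maharam's theorem in the following form; see~\cite[\S\S14--15]{Lac}. For every measure $\mu$ and $p\in[1,\infty)$ there is a linear isometry
\begin{equation}\label{eq:maharam}
L_p(\mu)\cong\bigg(\bigoplus_{i\in I}L_p^{\Gamma_i}\bigg)_p,
\end{equation}
where each $\Gamma_i$ is either infinite or empty, with $L_p^\emptyset=\R$. If $\mu$ is finite then $I$ can be taken to be countable. Recall also that $L_p^\Gamma$ has density character $|\Gamma|$ when $\Gamma$ is infinite.

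\begin{proof}[Proof of Corollary~\ref{cor:prob}]
The separable case is due to Heinrich and Mankiewicz~\cite{HM}. If $L_p(\mu)$ is not separable then some $\Gamma_i$ in~\eqref{eq:maharam} is uncountable. By Theorem~\ref{thm:main}, $L_p(\mu)$ is then Lipschitz isomorphic to a space that contains $\ell_p(\Gamma_i)$. By Lemma~\ref{lem:no lp}, that space is not isomorphic to $L_p(\mu)$.
\end{proof}

For Theorem~\ref{thm:class} we need a nonlinear obstruction. The proof of the following lemma adapts two known arguments to the nonseparable setting: the approximate midpoint argument when $p<2$ (see~\cite{Bou} and~\cite[Ch.~10]{BL}), and that of Kalton and Randrianarivony~\cite{KR} when $p>2$.

\begin{lemma}\label{lem:no l2}
Fix $p\in(1,\infty)\setminus\{2\}$ and an uncountable set $\Gamma$. Let $Y=\left(\bigoplus_{i\in I}Y_i\right)_p$, where each Banach space $Y_i$ has density character less than $|\Gamma|$. Then there do not exist $f:\ell_2(\Gamma)\to Y$ and $B\in[1,\infty)$ such that
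\begin{equation}\label{eq:large distances}
\|x-y\|\ge1\implies\|x-y\|\le\|f(x)-f(y)\|\le B\|x-y\|.
\end{equation}
\end{lemma}

\begin{proof}
Assume for contradiction that~\eqref{eq:large distances} holds. By a tail projection we mean an operator $T:Y\to Y$ that sets finitely many coordinates to zero and fixes the others. We write $T'y=y-Ty$. If $T$ is a tail projection, and $A\subseteq\ell_2(\Gamma)$ has cardinality $|\Gamma|$ and is $t$-separated for some $t\ge1$, then
\begin{equation}\label{eq:pigeonhole}
t\le2\sup_{w\in A}\|Tf(w)\|.
\end{equation}
Indeed, the range of $T'$ has density character less than $|\Gamma|$, so there are distinct $w,w'\in A$ for which $\|T'f(w)-T'f(w')\|$ is arbitrarily small.

Suppose first that $p<2$. For $s\ge1$ let $B_s$ be the supremum of $\|f(x)-f(y)\|/\|x-y\|$ over all pairs with $\|x-y\|\ge s$, and let $B_\infty=\lim_{s\to\infty}B_s\in[1,B]$. Fix $\delta\in(0,\frac14)$. We can choose $s\ge1/\sqrt\delta$ and $x,y\in\ell_2(\Gamma)$ such that, writing $a=B_\infty s$,
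$$
B_s\le(1+\delta)B_\infty,\qquad\|x-y\|=2s,\qquad\|f(x)-f(y)\|\ge2(1-\delta)a.
$$
Take a tail projection $T$ with $\|Tf(x)\|,\|Tf(y)\|\le\delta a$. Then $\|T'f(x)-T'f(y)\|\ge2(1-2\delta)a$. Let $A$ consist of the vectors $\frac12(x+y)+\sqrt\delta se_\gamma$, where $\gamma$ lies outside the supports of $x$ and $y$. Every $w\in A$ is at distance $s\sqrt{1+\delta}$ from both $x$ and $y$, so $f(w)$ is within $(1+\delta)^2a$ of both $f(x)$ and $f(y)$. For at least one $u\in\{x,y\}$ we have $\|T'f(w)-T'f(u)\|\ge(1-2\delta)a$, and then
$$
\|Tf(w)-Tf(u)\|^p\le\left((1+\delta)^{2p}-(1-2\delta)^p\right)a^p\le10\delta a^p.
$$
Thus $\|Tf(w)\|\le11\delta^{1/p}Bs$ on $A$. Since $A$ is $\sqrt{2\delta}s$-separated, \eqref{eq:pigeonhole} gives $\sqrt{2\delta}\le22B\delta^{1/p}$. This is false for small $\delta$.

Suppose now that $p>2$. Fix $n\in\N$ and identify $\ell_2(\Gamma)$ with $\ell_2(\{1,\ldots,n\}\times\Gamma)$. For $\gamma=(\gamma_1,\ldots,\gamma_n)\in\Gamma^n$ set
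$$
x(\gamma)\eqdef\sum_{j=1}^ne_{j,\gamma_j}\qquad\mathrm{and}\qquad g_n(\gamma)\eqdef\big(\|f(x(\gamma))_i\|\big)_{i\in I}\in\ell_p(I).
$$
Changing one entry of $\gamma$ changes $g_n(\gamma)$ by at most $\sqrt2B$. Let $\U$ be an ultrafilter on $\Gamma$ all of whose members have cardinality $|\Gamma|$. For $j=n,\ldots,1$ define $g_{j-1}(\gamma_1,\ldots,\gamma_{j-1})$ to be the coordinatewise limit of $g_j(\gamma_1,\ldots,\gamma_j)$ as $\gamma_j\to\U$. By lower semicontinuity of the norm, each $g_j$ takes values in $\ell_p(I)$ and changes by at most $\sqrt2B$ when one entry is changed. Hence $\|g_j-g_{j-1}\|\le\sqrt2B$ pointwise. Since $g_j-g_{j-1}\to0$ coordinatewise as $\gamma_j\to\U$,
$$
\lim_{\gamma_j\to\U}\|g_j-g_0\|^p=\|g_{j-1}-g_0\|^p+\lim_{\gamma_j\to\U}\|g_j-g_{j-1}\|^p<\|g_{j-1}-g_0\|^p+(2B)^p.
$$
We can therefore choose $\gamma_1,\ldots,\gamma_n$ successively, outside any prescribed set of cardinality less than $|\Gamma|$, so that $\|g_n(\gamma)-g_0\|\le2Bn^{1/p}$. It follows that a maximal family of such tuples with pairwise disjoint sets of entries has cardinality $|\Gamma|$. The corresponding vectors $x(\gamma)$ form a $\sqrt{2n}$-separated set $A$. Choose a finite subset of $I$ outside which $g_0$ has norm at most $1$, and let $T$ be the associated tail projection. Then $\|Tf(w)\|\le2Bn^{1/p}+1$ for all $w\in A$, which contradicts~\eqref{eq:pigeonhole} for large $n$.
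\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Clearly (i) implies (ii). We will show that either one of (ii) and (iii) implies both (i) and (iii).

By Khintchine's inequality, $L_p^\Gamma$ contains an isomorphic copy of $\ell_2(\Gamma)$. A uniform homeomorphism between Banach spaces preserves density character and is bi-Lipschitz for large distances; see~\cite[Ch.~1]{BL}. So, under either (ii) or (iii), the space $L_p(\mu)$ has density character $|\Gamma|$ and there is a mapping $f:\ell_2(\Gamma)\to L_p(\mu)$ that satisfies~\eqref{eq:large distances}. The first fact shows that in~\eqref{eq:maharam} we have $|I|\le|\Gamma|$ and $|\Gamma_i|\le|\Gamma|$ for all $i$. The second fact and Lemma~\ref{lem:no l2} show that $|\Gamma_i|=|\Gamma|$ for some $i$.

Consequently $L_p(\mu)\cong L_p^\Gamma\oplus_pG$, where $G$ is isometric to a complemented subspace of $Y=\ell_p(\Gamma,L_p^\Gamma)$. In particular, (iii) holds. Since $Y$ is isometric to $\ell_p(Y)$, Pe{\l}czy\'nski's decomposition method shows that $Y\oplus G$ is isomorphic to $Y$. By Theorem~\ref{thm:main}, $L_p(\mu)$ is Lipschitz isomorphic to $Y\oplus G$, and $Y$ is Lipschitz isomorphic to $L_p^\Gamma$. This proves (i).
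\end{proof}

\section{An almost isometric example}\label{sec:example}

\begin{proof}[Proof of Theorem~\ref{thm:isometric}]
Let $\Gamma$ be uncountable, write $q_j=2-1/(2j)$, and define
$$
X\eqdef\bigg(\bigoplus_{j=1}^\infty\ell_{q_j}(\Gamma)\bigg)_2\qquad\mathrm{and}\qquad Y\eqdef\ell_2(\Gamma)\oplus_2X.
$$
For $q\in(1,2]$ the norm of $\ell_q(\Gamma)$ satisfies $2\|x\|^2+2(q-1)\|y\|^2\le\|x+y\|^2+\|x-y\|^2$; see~\cite{BCL}. Since $q_j\ge\frac32$, both $X$ and $Y$ satisfy~\eqref{eq:2 convex}. By Pitt's theorem, every bounded operator from $\ell_2(\Gamma)$ to $\ell_{q_j}(\Gamma)$ is compact. Hence every bounded operator from $\ell_2(\Gamma)$ to $X$ has separable range, and $Y$ is not isomorphic to a subspace of $X$.

Partition $\N$ into infinite sets $\{I_k\}_{k=1}^\infty$ and let $E_k=(\bigoplus_{j\in I_k}\ell_{q_j}(\Gamma))_2$, so that $X=(\bigoplus_{k=1}^\infty E_k)_2$. Given $k,N\in\N$ and $K>1$, choose $j\in I_k$ with $(N+1)^{1/q_j-1/2}\le K$. Let $J_\gamma:\R\to E_k$ and $P_\gamma:E_k\to\R$ be given by the unit vectors and the coordinate functionals of the summand $\ell_{q_j}(\Gamma)$.

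If $|S|\le N$ then the norm of $x\in\ell_{q_j}(\Gamma)$ is the $\ell_{q_j}$ norm of at most $N+1$ numbers, namely $\{x_\gamma\}_{\gamma\in S}$ and $\|x\mathbf 1_{\Gamma\setminus S}\|_{q_j}$. By the choice of $j$, it is within a factor $K$ of the Euclidean norm of these numbers. Thus~\eqref{eq:system} holds in $E_k$ with $p=2$. We have shown that $\ell_2(\Gamma)$ is a sparse summand of each $E_k$ with every constant $K>1$. Theorem~\ref{thm:absorb}, in which now $\lambda=1$, gives $d_\Lip(X,Y)=1$.
\end{proof}

\end{document}
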